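\documentclass[11pt]{article}
\usepackage[margin=30mm]{geometry}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathbb{E}}
\newcommand{\ceil}[1]{\left\lceil#1\right\rceil}
\newcommand{\floor}[1]{\left\lfloor#1\right\rfloor}
\DeclareMathOperator{\rk}{rk}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\begin{document}

\noindent{\Large\bfseries\scshape Thickness and Size of Graphs}

\bigskip
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
\noindent\emph{Abstract.}
This paper determines, up to an additive constant, the largest possible thickness of a graph with a given number of edges. Here the \emph{thickness} of a graph is the least number of planar subgraphs that cover its edges. We prove that every graph with $m$ edges has thickness at most $\sqrt{m/16}+O(1)$, as conjectured by Dean, Hutchinson and Scheinerman in 1991. Balanced complete bipartite graphs attain this bound. We also determine the thickness of every complete bipartite graph, which settles the cases left open by Beineke, Harary and Moon in 1964.

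\section{Introduction}

How many edges must a graph have if it cannot be split into few planar subgraphs? A first guess is that complete graphs are the most economical examples. The guess is wrong. A complete graph with $m$ edges splits into about $\sqrt{m/18}$ planar subgraphs, whereas a balanced complete bipartite graph with $m$ edges needs about $\sqrt{m/16}$. The bipartite graph is less dense, but its planar subgraphs have no triangles, and the second effect is the stronger one. This paper shows that no compromise between the two effects does better.

\subsection{Thickness and Arboricity}

The \emph{thickness} $\theta(G)$ of a graph\footnote{Graphs are finite and simple. Unless stated otherwise, $G$ has $n$ vertices and $m$ edges. We write $N(v)$ for the neighbourhood of $v$, and $[a,b]$ for $\{a,\dots,b\}$. For a function $f$ and a set $S$, let $f(S):=\sum_{s\in S}f(s)$.} $G$ is the least number of planar subgraphs whose union is $G$; see \cite{Beineke97,MOS98} for surveys. With forests in place of planar subgraphs one obtains the \emph{arboricity}. By the theorem of Nash-Williams \cite{NW64}, the arboricity is the maximum of $\ceil{|E(H)|/(|V(H)|-1)}$ over the subgraphs $H$ with at least two vertices. Since $|E(H)|\leq\min\{m,(|V(H)|-1)^2\}$,
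\begin{equation}\label{eq:crude}
\theta(G)\leq\ceil{\sqrt m\,}.
\end{equation}
Dean, Hutchinson and Scheinerman \cite{DHS91} proved that $\theta(G)\leq\sqrt{m/3}+\frac32$, and conjectured that
\[\theta(G)\leq\sqrt{m/16}+O(1);\]
also see \cite{MOS98,PM05}. As far as we know, the leading constant in their bound has not been improved since.

Exact values of thickness are rare. It is known that $\theta(K_n)=\floor{(n+7)/6}$ for $n\neq9,10$ \cite{AG76,BH65}. For $p+q\geq3$, Euler's formula gives
\begin{equation}\label{eq:euler}
\theta(K_{p,q})\geq\ceil{\frac{pq}{2(p+q-2)}}.
\end{equation}
Beineke, Harary and Moon \cite{BHM64} proved equality, except possibly when $p\leq q$ are both odd and $q=\floor{2k(p-2)/(p-2k)}$ for some integer $k$. A small excluded case is $K_{19,29}$. Some excluded cases were settled later, but to our knowledge the general problem has remained open; see \cite{Beineke97,MOS98}.

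Our approach is related to two ideas in the work of Dujmovi\'c and Wood \cite{DW18}. They tie thickness and antithickness to arboricity, so that a partition problem about drawings becomes a density condition. They also construct extremal graphs of given thickness by re-indexing a single planar graph with modular arithmetic, in such a way that the copies are edge-disjoint. Used directly on $K_{p,p}$, the first idea loses a factor of $2$. The next example shows how to avoid this loss.

\subsection{An Example: Doubled Trees}

Suppose that some of the vertices of a graph have been partitioned into \emph{pairs}. A \emph{tile} is a subgraph that consists of one or more whole pairs and possibly some unpaired vertices, and that is planar even after an edge is added inside each of its pairs. We call these added edges \emph{hinges}. The \emph{cost} of a tile is its number of pairs minus $1$. A set of tiles is \emph{acyclic} if no unpaired vertex is in two of the tiles, and the incidence graph between tiles and pairs is a forest.

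\begin{lem}\label{lem:glue}
The union of an acyclic set of tiles is planar.
\end{lem}

\begin{proof}
Add the hinges. The tiles can be ordered so that each meets the union of its predecessors in one pair or not at all. Gluing two planar graphs along an edge preserves planarity.
\end{proof}

Now pair up the vertices on each side of $K_{2r,2s}$. Two pairs on opposite sides induce a $4$-cycle, which is a tile since $K_4$ is planar. These tiles correspond to the edges of $K_{r,s}$. So $\theta(K_{2r,2s})$ is at most the arboricity of $K_{r,s}$, which is $\ceil{rs/(r+s-1)}$. This matches \eqref{eq:euler}. Pairing vertices in this way goes back to \cite{BHM64}, and the planarity of doubled forests appears in the work of Albertson, Boutin and Gethner \cite{ABG10}.

\subsection{Main Result}

We prove the conjecture of Dean, Hutchinson and Scheinerman.

\begin{thm}\label{thm:main}
If $m$ is sufficiently large, then every graph with $m$ edges has thickness at most $\sqrt{m/16}+10$. Hence $\theta(G)\leq\sqrt{m/16}+O(1)$ for every graph $G$.
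\end{thm}

By \eqref{eq:euler} with $p=q$, only the additive constant can be improved.

The proof follows the stability method of Simonovits \cite{Sim68}. Consider a sequence of graphs with $m\to\infty$, to which all asymptotic notation refers. The sequence is \emph{nearly complete bipartite} if its graphs have disjoint vertex sets $A_0$ and $B_0$, each of size $(1+o(1))\sqrt m$, with $m-o(m)$ edges between them.

\begin{thm}\label{thm:stable}
Every sequence of graphs with $m\to\infty$, $n\leq8\sqrt m$ and $\theta\geq\sqrt m/4$ is nearly complete bipartite.
\end{thm}

\begin{thm}\label{thm:near}
In a nearly complete bipartite sequence of graphs with minimum degree at least $\sqrt m/4$, all but finitely many graphs have thickness at most $\sqrt m/4+10$.
\end{thm}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Suppose that there is a sequence of counterexamples with $m\to\infty$, and thus $\theta\to\infty$. Replace each graph by a vertex-minimal induced subgraph $G$ with the same thickness $\theta$. We still have $\theta>\sqrt m/4+10$ and $m\to\infty$. For each vertex $v$, the graph $G-v$ splits into $\theta-1$ planar subgraphs. If $\deg v\leq\theta-1$, then the edges at $v$ could be added to distinct subgraphs as pendant edges. Thus $G$ has minimum degree at least $\theta>\sqrt m/4$, implying $n\leq8\sqrt m$. Theorems~\ref{thm:stable} and~\ref{thm:near} now give a contradiction. Finally, \eqref{eq:crude} handles bounded $m$.
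\end{proof}

Sections~\ref{sec:weights} and~\ref{sec:stable} prove Theorem~\ref{thm:stable}. Section~\ref{sec:near} proves Theorem~\ref{thm:near}. There, modular re-indexing deals with the atypical vertices, and an arboricity condition on the pairs deals with the bulk of the graph.

\subsection{Other Contributions}

Section~\ref{sec:bip} uses modular re-indexing again to show that \eqref{eq:euler} is always an equality. It can be read independently of the other sections.

\begin{thm}\label{thm:bip}
For all positive integers $p$ and $q$ with $p+q\geq3$,
\[\theta(K_{p,q})=\ceil{\frac{pq}{2(p+q-2)}}.\]
\end{thm}

\section{Planar Packings and Weights}\label{sec:weights}

This section shows that large thickness in a dense graph is witnessed by weights on the vertices and edges. The passage from fractional to integer packings is in the spirit of Haxell and R\"odl \cite{HR01}.

We need two known results. A \emph{fractional matching} in a hypergraph gives the edges non-negative weights, with total at most $1$ at each vertex. The \emph{codegree} of two distinct vertices is the total weight of the edges that contain both. The first result is Kahn's form of the Frankl--R\"odl--Pippenger theorem.

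\begin{thm}[\cite{Kahn96}]\label{thm:kahn}
For all $h$ and $\xi>0$ there exists $\zeta>0$ such that the following holds. If a hypergraph with edges of size at most $h$ has a fractional matching of total weight $\tau$ with all codegrees at most $\zeta$, then it has a matching with at least $(1-\xi)\tau$ edges.
\end{thm}

The second is supersaturation for complete partite hypergraphs.

\begin{thm}[\cite{ES83}]\label{thm:super}
For all $\rho>0$ and positive integers $t_1,\dots,t_h$ there exists $c>0$ such that the following holds for every sufficiently large $n$-element set $V$. Each subset of $V^h$ of size at least $\rho n^h$ contains at least $cn^{t_1+\dots+t_h}$ products $V_1\times\dots\times V_h$ of pairwise disjoint sets with $|V_i|=t_i$.
\end{thm}

From now on, a function on the edges is taken to be $0$ on non-edges.

\begin{lem}\label{lem:weights}
For every $\eps\in(0,1)$ there exists $K$ such that the following holds for every $\rho>0$ and all sufficiently large $n$. Every $n$-vertex graph $G=(V,E)$ with thickness $\theta\geq3\eps n$ has weights $w:V\to\mathbb R$ and $y:E\to\mathbb R$, with $1\leq w\leq K$ and $y\geq0$, such that:
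\begin{enumerate}[(a)]
\item $2y(uv)\leq\min\{w(u),w(v)\}$ for every edge $uv$;
\item $2\big(y(uv)+y(ua)+y(va)\big)\leq w(u)+w(v)$ for all but at most $\rho n^3$ ordered triples $(u,v,a)$ of distinct vertices;
\item $y(E)\geq(\theta-2\eps n)\,w(V)$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\eta:=\eps^2/3$ and $K_0:=1/(\eps\eta)$. Fix an integer $t\geq(2K_0+1)/\eta$. We may assume that $\rho\leq\eta$. Let $L$ be a constant that is large in terms of $t$ and $\rho$. Let $k:=\ceil{\theta-2\eps n}$, so that $\eps n\leq k\leq n$.

A \emph{piece} is a subgraph of $G$ that is either a copy of $K_{2,3t}$, or a \emph{bipyramid} formed by a $2t$-cycle and two \emph{apexes} adjacent to the whole cycle. Each piece $F$ is planar and has $6t$ edges. Let $|F|$ be its number of vertices. Consider the linear program that maximises $6t\sum_Fx_F$ subject to
\[
\sum_{F\ni e}x_F\leq1\quad(e\in E),\qquad
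\sum_{F\ni v}x_F\leq k\quad(v\in V),\qquad
0\leq x_F\leq Ln^{2-|F|}.
\]

We claim that the optimum is less than $m-\eps^2n^2$. Suppose not. Form a hypergraph with vertex set $E\cup(V\times[1,k])$. For each piece $F$ and each $i\in[1,k]$, include the hyperedge $E(F)\cup(V(F)\times\{i\})$ with weight $x_F/k$. This is a fractional matching. The pieces through $j$ given vertices of $G$ have total $x$-weight $O(n^{2-j})$. So two elements of $E$ have codegree $O(1/n)$, and two elements of $V\times[1,k]$ have codegree $O(1/k)$. An element of $E$ and an element of $V\times[1,k]$ have codegree at most $1/k$.

By Theorem~\ref{thm:kahn} with $\xi=\eps^2$, some matching covers all but at most $2\eps^2n^2$ elements of $E$. Pieces in this matching with the same index $i$ are vertex-disjoint, so their union is planar. Applying \eqref{eq:crude} to the uncovered edges gives $\theta\leq k+\lceil\sqrt2\,\eps n\rceil<\theta$. This proves the claim.

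By linear programming duality, there are non-negative $\alpha(e)$, $w_0(v)$ and $\gamma_F$ with $\alpha(E(F))+w_0(V(F))+\gamma_F\geq6t$ for every piece $F$, and
\[\alpha(E)+k\,w_0(V)+L\sum_Fn^{2-|F|}\gamma_F<m-\eps^2n^2.\]
Let $y_0(e):=1-\alpha(e)\leq1$. Then $\gamma_F\geq y_0(E(F))-w_0(V(F))$ for every piece $F$, and
\begin{equation}\label{eq:dual}
n^2\;\geq\; y_0(E)\;>\;k\,w_0(V)+L\sum_Fn^{2-|F|}\gamma_F+\eps^2n^2.
\end{equation}
Call $F$ \emph{violated} if $y_0(E(F))\geq w_0(V(F))+1$. By \eqref{eq:dual}, for each $j$ there are at most $n^j/L$ violated pieces with $j$ vertices. Also $w_0(V)\leq n/\eps$, so at most $\eta n$ vertices have $w_0>K_0$. Obtain $G'$ from $G$ by deleting these vertices and all edges with $y_0\leq0$.

An ordered pair $(u,a)$ is \emph{bad} if $ua\in E(G')$ and $2y_0(ua)>w_0(u)+\eta$. Say $V_1\times V_2$ consists of bad pairs, where $|V_1|=3t$ and $|V_2|=2$. The corresponding copy $F$ of $K_{2,3t}$ is violated, since
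\[y_0(E(F))>w_0(V_1)+3t\eta\geq w_0(V(F))-2K_0+3t\eta.\]
As $L$ is large, Theorem~\ref{thm:super} shows that there are fewer than $\rho n^2$ bad pairs.

An ordered triple $(u,v,a)$ is \emph{bad} if it spans a triangle of $G'$ and
\[2\big(y_0(uv)+y_0(ua)+y_0(va)\big)>w_0(u)+w_0(v)+\eta.\]
Say $V_1\times V_2\times V_3$ consists of bad triples, where $|V_1|=|V_2|=t$ and $|V_3|=2$. Let $F$ be a bipyramid whose cycle alternates between $V_1$ and $V_2$ and whose apexes form $V_3$. Sum the above inequality over the $4t$ faces of $F$. Each edge is in two faces and each cycle vertex is in four, so $y_0(E(F))>w_0(V_1\cup V_2)+t\eta$. Thus $F$ is violated. Each piece arises from a number of products that is bounded in terms of $t$. So by Theorem~\ref{thm:super} there are fewer than $\rho n^3$ bad triples.

Let $w:=w_0+\eta$ on $V(G')$, and $w:=\eta$ elsewhere. Let $y:=y_0$ on the edges of $G'$ that are bad in neither direction, and $y:=0$ elsewhere. Then (a) holds. The inequality in (b) follows from (a) if one of the three values of $y$ is $0$, and otherwise it can fail only for a bad triple. By \eqref{eq:dual},
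\[y(E)\geq y_0(E)-2\eta n^2>k\,w_0(V)+\eta n^2\geq k\,w(V),\]
which gives (c). Finally, divide $w$ and $y$ by $\eta$, and let $K:=1+K_0/\eta$.
\end{proof}

\section{Thick Graphs are Nearly Complete Bipartite}\label{sec:stable}

This section analyses the weights from Lemma~\ref{lem:weights}. The central identity \eqref{eq:identity} is a weighted relative of the degree-counting proof of Mantel's theorem.

\begin{proof}[Proof of Theorem~\ref{thm:stable}]
We have $\theta\geq n/32$. Apply Lemma~\ref{lem:weights} with $\rho=\eps/K^3$, where $\eps\to0$ slowly enough along the sequence. Let $W:=w(V)$. By (c),
\begin{equation}\label{eq:mass}
y(E)\geq(1-o(1))\,W\sqrt m/4.
\end{equation}
Random vertices are chosen independently, with $v$ having probability $w(v)/W$. `Almost all' refers to this distribution. Define
\[z(uv):=\frac{2y(uv)}{\sqrt{w(u)w(v)}}\qquad\text{and}\qquad S(u,v,a):=z(uv)+z(ua)+z(va),\]
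where $z(uu):=0$. By (a), $0\leq z\leq1$.

We first show that $S\leq2$ for almost all triples. This inequality is clear if two of the vertices coincide. The probability that some ordering of a random triple fails (b) is at most $6\rho K^3=o(1)$. So consider a triple that satisfies (b), ordered so that $w(u)\leq w(v)\leq w(a)$. Let $\sigma:=\sqrt{w(u)/w(v)}\leq1$ and $Y:=2(y(uv)+y(ua))/w(v)$. By (a), $Y\leq2\sigma^2$. We have $z(uv)+z(ua)\leq Y/\sigma$, and (b) gives $z(va)\leq1+\sigma^2-Y$. Thus
\[S\leq1+\sigma^2+2\sigma^2\left(\tfrac1\sigma-1\right)=2-(1-\sigma)^2\leq2.\]

Let $d(u)$ be the mean of $z(uv)$ over a random vertex $v$. Then $\E S=3\,\E d$ and $\E S^2=3\,\E z^2+6\,\E d^2$. Hence
\begin{equation}\label{eq:identity}
3\,\E z^2+6\,\E\big[(d-\tfrac12)^2\big]+\E\big[S(2-S)\big]=\tfrac32.
\end{equation}
By the Cauchy--Schwarz inequality and \eqref{eq:mass},
\[\E z^2=\frac8{W^2}\sum_{e\in E}y(e)^2\geq\frac{8\,y(E)^2}{mW^2}\geq\tfrac12-o(1).\]
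Since $S(2-S)$ is bounded and almost always non-negative, \eqref{eq:identity} forces all these estimates to be tight. That is, with $\bar y:=y(E)/m$,
\begin{gather}
\E\big[(d-\tfrac12)^2\big]=o(1),\qquad \E\,|S(2-S)|=o(1),\label{eq:tight1}\\
m\bar y^2=(1+o(1))W^2/16,\qquad\sum_{e\in E}(y(e)-\bar y)^2=o(W^2).\label{eq:tight2}
\end{gather}

Call a triple \emph{sharp} if $S$ is within $o(1)$ of $0$ or $2$. By \eqref{eq:tight1}, the $o(1)$ term can be chosen so that almost all triples are sharp. Since $\E S=\frac32+o(1)$, we have $S=o(1)$ with probability $\frac14+o(1)$. By Markov's inequality, we can therefore fix vertices $u$ and $v$ such that:
\begin{itemize}
\item $z(uv)=o(1)$ and $d(u)=\frac12+o(1)$,
\item $(u,v,a)$ is sharp for almost all $a$, and
\item $(u,a,b)$ is sharp for almost all $(a,b)$.
\end{itemize}
For almost all $a$, the sum $z(ua)+z(va)$ is within $o(1)$ of $0$ or $2$, and so $z(ua)$ is within $o(1)$ of $0$ or $1$. Let $A:=\{a:z(ua)<\frac12\}$ and $B:=V\setminus A$. Since $d(u)=\frac12+o(1)$, each of these sets has probability $\frac12+o(1)$. For almost all $(a,b)\in A\times B$ we have $S(u,a,b)=1+z(ab)+o(1)$, and sharpness gives $z(ab)=1-o(1)$.

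By (a), $z(ab)=1-o(1)$ implies $w(a)=(1+o(1))w(b)$. Fix a vertex $b\in B$ for which this holds for almost all $a\in A$, and let $\omega:=w(b)$. Then almost all vertices of $A$, and hence almost all vertices of $B$, have weight $(1+o(1))\omega$. Let $A_0\subseteq A$ and $B_0\subseteq B$ consist of these vertices. Both sets have size $(1+o(1))\nu$, where $\nu:=W/(2\omega)$, and our distribution is asymptotically uniform on them.

So there is a set $E_0$ of $(1+o(1))\nu^2$ edges between $A_0$ and $B_0$, each with $y=(1+o(1))\omega/2$. The sum of $y^2$ over $E_0$ is $(1+o(1))W^2/16$. By \eqref{eq:tight2} and the triangle inequality for the Euclidean norm,
\[|E_0|\,\bar y^2=(1+o(1))W^2/16=(1+o(1))\,m\bar y^2.\]
Therefore $|E_0|=m-o(m)$ and $\nu=(1+o(1))\sqrt m$.
\end{proof}

\section{Thickness of Nearly Complete Bipartite Graphs}\label{sec:near}

This section proves Theorem~\ref{thm:near}. Let $k:=\ceil{\sqrt m/4}+1$. We distribute most of the edges among $k$ planar \emph{layers}, and cover the rest by eight further planar subgraphs. This suffices, since $k+8\leq\sqrt m/4+10$. Fix a small absolute constant $\delta>0$. The constants implicit in $O(\cdot)$ do not depend on $\delta$, and $k$ is assumed to be large in terms of $\delta$.

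Let $A$ be the set of vertices $v$ with $|N(v)\mathbin\triangle B_0|\leq\delta k$. Let $B$ be the set of vertices $v$ with $|N(v)\mathbin\triangle A_0|\leq\delta k$. These sets are disjoint. Let $X$ be the set of all other vertices. Only $o(k)$ vertices lie outside $A_0\cup B_0$, by the minimum degree condition. Also, $G$ differs in $o(k^2)$ edges from the complete bipartite graph on $A_0$ and $B_0$. Hence $A\mathbin\triangle A_0$, $B\mathbin\triangle B_0$ and $X$ have size $o(k)$.

Set aside at most one vertex from each of $A$ and $B$, so that $|A|=2r$ and $|B|=2s$. Both $r$ and $s$ are $(2+o(1))k$. An edge between $A$ and $B$ is a \emph{cross edge}. An edge inside $A$ or inside $B$ is an \emph{inner edge}. A non-adjacent pair of vertices, one in $A$ and one in $B$, is a \emph{missing edge}. There are $o(k^2)$ inner and missing edges, and at most $2\delta k$ of them at each vertex. Let $\mu$ be the number of missing edges. Let $D$ be the number of edges between $X$ and $A\cup B$. Then
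\begin{equation}\label{eq:count}
4rs-\mu+D\leq m\qquad\text{and}\qquad D\leq9k|X|.
\end{equation}

We shall partition each of $A$ and $B$ into pairs, leaving $X$ unpaired. For pairs $U\subseteq A$ and $V\subseteq B$, the \emph{block} $UV$ is the set of edges between them. It is \emph{full} if it has four edges. The \emph{deficit} of a tile is four times its cost, minus its number of cross edges. For example, a full block is a tile with deficit $0$.

The following operation is used repeatedly. Say the hinge of a pair $U$ lies on a face of a plane graph, and $V$ is a new pair. Draw the complete graph on $U\cup V$ in that face, as a triangle on the hinge of $U$ with one vertex of $V$ inside. We say that $V$ is \emph{hung} on $U$. The other vertex of $V$, which we may choose, is \emph{exposed} to the rest of the face.

\subsection{Atypical Vertices}

Say $X=\{x_1,\dots,x_{|X|}\}$. Let $g:=\min\{k-|X|,\floor{r/2},\floor{s/2}\}=k-o(k)$. Partition $G[X]$ into at most $|X|$ stars, and put them in distinct layers among $g+1,\dots,k$. These layers will contain no other edge incident to $X$.

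We arrange the pairs of $A$ into \emph{groups} $A\langle i\rangle$, and the pairs of $B$ into groups $B\langle i\rangle$, where $i\in\mathbb Z_g$. Each group has two or three pairs, so only $o(k)$ groups have three. For $\ell\in[1,g]$, the \emph{window} of $x_j$ in layer $\ell$ is
\[A\langle\ell+j\rangle\cup B\langle\ell+2j\rangle.\]
This re-indexing is in the spirit of the compatible bijections in \cite{DW18}. The windows of $x_j$ partition $A\cup B$. Since $2|X|<g$, the windows in one layer are disjoint. The two group indices determine $j$ and $\ell$, so each block lies in at most one window.

\begin{lem}\label{lem:windows}
There is a constant $\beta=\beta(\delta)>0$ such that, for some choice of the pairs and groups, the following holds. For each window of each $x\in X$ there is a tile, on $x$ and some pairs of the window, that contains every edge from $x$ to the window. Moreover, these tiles have total deficit at most
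\[\tfrac12D+\tfrac14\mu-\beta k|X|.\]
\end{lem}

\begin{proof}
Consider a window of $x$. Let $P_0,\dots,P_t$ be distinct pairs of the window, alternating between $A$ and $B$, that contain all the neighbours of $x$ in the window. Assume for now that no edge is missing. Omit one edge from each block $P_{i-1}P_i$. With its two hinges, this block becomes a quadrilateral with a diagonal. These quadrilaterals form a strip with every vertex on the outer face, where we place $x$.

If $t\geq2$ and the end pair $P_0$ contains at most one neighbour of $x$, then we instead hang $P_0$ on $P_1$, exposing that neighbour if there is one. In this case no edge of $P_0P_1$ is omitted. The same applies to $P_t$. We obtain a tile of cost $t$. In general, its deficit is at most the number $f$ of omitted edges plus the number of missing edges in the window.

A window is \emph{standard} if it has two pairs on each side. In a non-standard window, use all the pairs, so that $f\leq5$. Now consider a standard window. Say $\lambda$ of its pairs contain a neighbour of $x$, and $\phi$ of these contain two. Then $x$ has $d=\lambda+\phi$ neighbours in the window.

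Case 1. $\lambda\leq1$: Take $t=0$. Then $f=0$.

Case 2. $\lambda=2$, with both pairs on the same side: Take $t=2$ with these pairs at the ends. Then $f=\phi$.

Case 3. $\lambda=2$, with the pairs on opposite sides: Take $t=2$, where one end contains no neighbour of $x$. Then $f\leq\min\{\phi,1\}$.

Case 4. $\lambda=3$: Take $t=2$. Then $f\leq\min\{\phi,2\}$.

Case 5. $\lambda=4$: Take $t=3$, and on each side let a pair with the fewest neighbours of $x$ be the end. Then $f\leq1+\phi/2$.

In each case $f\leq d/2$. Moreover, $f\leq(d-1)/2$ unless the set of neighbours of $x$ in the window is empty or is exactly one side of the window. Let $N:=N(x)\cap(A\cup B)$. The better bound therefore holds whenever the window meets each of $N$, $N\mathbin\triangle A$ and $N\mathbin\triangle B$. These three sets have size at least $\delta k/2$, by the minimum degree condition and the definition of $X$.

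Fix the group sizes, and assign the vertices of $A$ and of $B$ to their positions uniformly at random. A standard window consists of four random vertices from each side. So it meets all three sets with probability at least a positive constant that depends only on $\delta$. Each $x\in X$ has $k-o(k)$ standard windows and $o(k)$ others. Thus the expected sum of $f$ over all windows is at most $D/2-\beta k|X|$ for some $\beta=\beta(\delta)>0$.

A given missing edge lies in a window with probability at most $36g|X|/(4rs)=o(1)$. So the expected total deficit is within the claimed bound, and some choice attains it.
\end{proof}

Fix such a choice, and put each of these tiles in the layer of its window.

\subsection{Atypical Edges}

A block is \emph{free} if it is full and lies in no window. A cross edge is \emph{loose} if it is neither in a free block nor in one of the above tiles. Each pair is in at most $4\delta k+3|X|$ blocks that are not free. So each pair meets $O(\delta k)$ loose edges. In total there are at most $3\mu+36g|X|=o(k^2)$ loose edges.

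As long as possible, remove from the set of loose edges four edges whose ends lie in eight distinct pairs. Call each such quadruple a \emph{job}. The loose edges that remain are covered by at most six pairs. Together with the vertices set aside earlier, this gives at most $14$ vertices. The edges incident to any two vertices form a planar graph. So seven planar subgraphs cover the remaining loose edges and the edges at the vertices set aside. An eighth covers the inner edges that lie within a pair. Each other inner edge is also called a \emph{job}.

We cover each job by tiles with deficit $0$, using one or two further \emph{helper} pairs and some free blocks.

Say the job is an inner edge between pairs $U$ and $U'$. Take a helper $V$ on the other side, such that $UV$ and $U'V$ are free. Hang $U$ and $U'$ on opposite sides of the hinge of $V$, exposing the ends of the inner edge, and draw this edge in the outer face. The resulting tile has cost $2$ and eight cross edges.

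Now say the job is $\{e_1,e_2,e_3,e_4\}$, where $e_i$ joins the pairs $U_i\subseteq A$ and $V_i\subseteq B$. Take helpers $U\subseteq A$ and $V\subseteq B$, such that the nine blocks $UV$, $UV_i$ and $U_iV$ are free. Split $UV$ into two perfect matchings. One matching forms a $4$-cycle with the hinges of $U$ and $V$. Inside this cycle, hang $V_1$ on $U$ and hang $U_1$ on $V$, exposing the ends of $e_1$, and draw $e_1$. Outside the cycle, do the same for $e_2$. The resulting tile has cost $5$ and $2+16+2=20$ cross edges. The other matching gives a second such tile, which contains $e_3$ and $e_4$.

Process the jobs one at a time. Never use a block twice, and never choose a helper that has already been chosen at least $\delta k$ times. Since there are $o(k^2)$ jobs, the second rule excludes $o(k)$ pairs. At all times, each pair is in $O(\delta k)$ tiles, and in $O(\delta k)$ blocks that are used or not free. A new helper must form unused free blocks with at most five given pairs. So only $O(\delta k)$ of the $(2+o(1))k$ candidates are excluded, and a choice exists.

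Each new tile shares a pair with $O(\delta k)$ other tiles. Hence we can greedily assign the new tiles to the $k$ layers so that the tiles in each layer are vertex-disjoint.

\subsection{Completing the Layers}

Let $H$ be the bipartite graph whose vertices are the $r+s$ pairs, and whose edges are the unused free blocks. These blocks contain every edge not yet covered. For small $\delta$, the graph $H$ has minimum degree at least $1.9k$, and each pair is in at most $k/40$ tiles. Let $t_i$ be the total cost of the tiles in layer $i$. The next lemma is the analogue of the Nash-Williams condition for the whole graph.

\begin{lem}\label{lem:budget}
$|E(H)|+\sum_{i=1}^kt_i\leq k(r+s-1)$.
\end{lem}

\begin{proof}
Let $T$ be the left-hand side. Let $Q:=\sqrt{4rs}\leq r+s$ and $R:=\sqrt{4rs-\mu+D}$. By \eqref{eq:count}, $R\leq\sqrt m$. The tiles and the blocks of $H$ are edge-disjoint, and there are $Q^2-\mu$ cross edges. By Lemma~\ref{lem:windows},
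\[4T\;\leq\; Q^2-\mu+\tfrac12D+\tfrac14\mu-\beta k|X|
\;=\;QR+\tfrac12(Q-R)^2-\tfrac14\mu-\beta k|X|.\]
Now $|Q-R|\leq|Q^2-R^2|/Q\leq(\mu+D)/Q$ and $\mu+D=o(Q^2)$. Thus $(Q-R)^2\leq o(1)\cdot(\mu+9k|X|)$. Hence
\[4T\leq QR\leq(r+s)\sqrt m\leq(r+s-1)(\sqrt m+4)\leq4k(r+s-1).\qedhere\]
\end{proof}

Let $H_i$ be the multigraph obtained from $H$ by identifying the pairs of each tile in layer $i$. If a set of blocks is a forest in $H_i$, then together with the tiles of layer $i$ it is acyclic. By Lemma~\ref{lem:glue}, it remains to partition $E(H)$ into sets $F_1,\dots,F_k$ such that $F_i$ is a forest in $H_i$.

Let $\rk$ and $\rk_i$ be the rank functions of the cycle matroids of $H$ and $H_i$. The matroid partition theorem \cite{EF65}, which extends the Nash-Williams theorem, says that the desired partition exists if and only if
\begin{equation}\label{eq:matroid}
|F|\leq\sum_{i=1}^k\rk_i(F)\qquad\text{for every }F\subseteq E(H).
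\end{equation}
Identifying two vertices lowers the rank of $F$ by at most $1$, and has no effect unless both are incident to $F$.

Case 1. Every component of $F$ has at most $3.6k$ vertices: A bipartite graph with $j\geq2$ vertices has at most $j^2/4\leq(j-1)(j+2)/4$ edges. Thus $|F|\leq0.95k\rk(F)$. At most $2\rk(F)$ pairs are incident to $F$, and each is in at most $k/40$ tiles. So
\[\sum_i\rk_i(F)\geq k\rk(F)-\tfrac k{20}\rk(F)\geq|F|.\]

Case 2. Some component $C$ of $F$ has more than $3.6k$ vertices: Say $j$ vertices of $H$ lie outside $C$. Then $j\leq k/2$. So each of these vertices has at least $k$ edges of $H$ to $C$, and none of these edges is in $F$. By Lemma~\ref{lem:budget},
\[|F|\leq|E(H)|-kj\leq\sum_i(r+s-1-j-t_i)\leq\sum_i(\rk(F)-t_i)\leq\sum_i\rk_i(F).\]

This establishes \eqref{eq:matroid}, and completes the proofs of Theorems~\ref{thm:near} and~\ref{thm:main}.

\section{Thickness of Complete Bipartite Graphs}\label{sec:bip}

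This section proves Theorem~\ref{thm:bip}. No layers can be spared here, so we use a larger family of planar graphs than in the example of doubled paths.

\begin{lem}\label{lem:interval}
Let $G$ be a bipartite graph with sides $\{v_1,\dots,v_p\}$ and $B$. Suppose that the neighbours of each vertex of $B$ are consecutive in $(v_1,\dots,v_p)$, and that any three consecutive vertices have at most two common neighbours. Then $G$ is planar.
\end{lem}

\begin{proof}
Add the path $v_1\dots v_p$. Let $G_j$ be the subgraph induced by $v_1,\dots,v_j$ and the vertices of $B$ with at least three neighbours among them. It suffices to show that $G_p$ is planar, since the other vertices of $B$ can be drawn alongside the path.

We use induction on $j$, the case $j\leq2$ being trivial. Take a plane drawing of $G_j$. There, $v_j$ is adjacent to $v_{j-1}$ and to at most two vertices of $B$. So any two edges at $v_j$ are consecutive around $v_j$.

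Let $Z$ be the set of neighbours of $v_{j+1}$ in $B\cap V(G_{j+1})$. Each vertex of $Z$ is adjacent to $v_{j-1}$ and $v_j$, so $|Z|\leq2$. A vertex of $Z$ that is not in $G_j$ is \emph{new}, and has no other neighbour in $G_j$. Draw each new vertex alongside the edge $v_{j-1}v_j$.

If $|Z|=2$, then we can make the two edges from $v_j$ to $Z$ consecutive around $v_j$. If neither vertex is new, this already holds. If both are new, draw them on the same side of $v_{j-1}v_j$. If one is new, draw it on the side that faces the edge from $v_j$ to the other. In all cases, $v_{j+1}$ can now be placed close to $v_j$, and joined to $v_j$ and to $Z$ by following the edges from $v_j$ to $Z$. This is a plane drawing of $G_{j+1}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:bip}]
By \eqref{eq:euler}, it suffices to split $K_{p,q}$ into $k$ planar layers whenever $pq\leq2k(p+q-2)$. If $\min\{p,q\}\leq2k$, then give each layer the edges at two or fewer vertices of the smaller side. Now assume that $a:=p-2k$ and $b:=q-2k$ are positive. The hypothesis is equivalent to each of
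\begin{equation}\label{eq:room}
ab\leq4k(k-1)\qquad\text{and}\qquad qa\leq2k(p-2).
\end{equation}
In particular, $k\geq2$.

Suppose that $p\leq q$ are both odd. Then $a$ is odd and $a^2<(2k-1)^2$, so $a\leq2k-3$. If $k\leq3$, then $4k(k-1)/a$ is an even integer while $b$ is odd, so we may increase $q$ by $1$. After possibly swapping the sides, it is therefore enough to treat two cases. In each we define \emph{offsets} $c_1,\dots,c_k$.

\emph{Even case}: $p$ is even. Let $c_1=\dots=c_k=0$.

\emph{Odd case}: $p$ and $q$ are odd, $k\geq4$, and $2k+1\leq p\leq4k-3$. Choose $0=c_1<\dots<c_k=p-1$ with each difference $c_{i+1}-c_i$ equal to $2$ or $4$.

Let the sides be $\mathbb Z_p$ and $B$. Layer $i$ uses the ordering $(c_i,c_i+1,\dots,c_i+p-1)$ of $\mathbb Z_p$. For $j\in[1,p-2]$, the \emph{slot} $(i,j)$ stands for the three vertices $c_i+j-1,\,c_i+j,\,c_i+j+1$ in layer $i$. List the slots in lexicographic order, and then repeat this list once. The result has $2k(p-2)$ entries.

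Starting from the front, cut off $q$ \emph{runs} of $a$ consecutive entries, one for each vertex of $B$. There is one exception. In the odd case, a run that meets both copies of the list is \emph{special}, and is given one more entry. There is enough room by \eqref{eq:room}, since $qa$ is odd in the odd case.

Consider a vertex $v\in B$. Since $a+1\leq p-2$, its run lies in one layer, or passes from the end of one layer to the start of another. In each of these layers, join $v$ to all the vertices of its slots. Note that $h$ consecutive slots give an arc of $h+2$ vertices in $\mathbb Z_p$. We split the rest of $\mathbb Z_p$ into \emph{short arcs} with at most two vertices, one for each layer not yet used by $v$.

Case 1. The run lies in one layer: What remains is an arc of $2k-2$ vertices, which we split into $k-1$ short arcs.

Case 2. The run meets two layers and is not special: One arc ends at $c_i-1$, and the other starts at the offset of the next layer. Between them lie $d$ vertices, where $d=0$ in the even case and $d\in\{2,4\}$ in the odd case. The arcs have total length $a+4$, and $d\leq2k-4$, so they are disjoint. What remains is two possibly empty arcs, of even lengths $d$ and $2k-4-d$. We split these into $k-2$ short arcs.

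Case 3. The run is special: One arc ends at $p-2$ and the other starts at $0$. They have total length $a+5\leq p-1$, so they are disjoint. What remains is the vertex $p-1$ and an arc of $2k-6$ vertices. Again we obtain $k-2$ short arcs.

A short arc is consecutive in the ordering of layer $i$ unless it equals $\{c_i-1,c_i\}$. In the even case this never happens, since $a$ and $p-2$ are even, and so every arc has even length and starts at an even vertex. In the odd case the offsets are distinct. So each layer forbids at most one short arc of $v$, and each short arc is forbidden by at most one layer. There are $j\geq k-2\geq2$ short arcs, and $K_{j,j}$ minus a matching has a perfect matching. Thus in both cases the short arcs can be matched to the unused layers, so that each arc is consecutive in its layer. Join $v$ to each short arc in that layer.

Every edge of $K_{p,q}$ is now in exactly one layer, and in each layer the neighbours of each vertex of $B$ are consecutive. A vertex of $B$ is adjacent to three consecutive vertices in a layer only if the corresponding slot is in its run. Each slot is listed twice. By Lemma~\ref{lem:interval}, every layer is planar.
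\end{proof}

For example, $K_{19,29}$ has thickness $6$.

We finish with an open problem. Theorems~\ref{thm:main} and~\ref{thm:bip} show that, for large $k$, the minimum number of edges in a graph with thickness $k$ lies between $(4k-40)^2$ and $(4k-5)^2$. The upper bound comes from $K_{4k-5,4k-5}$. Determining this minimum exactly remains open.

\end{document}
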